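# The sharp threshold for quasi-Gaussianity of the stochastic Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the fixed-time law of the Navier–Stokes equations with dissipation $(-\Delta)^\gamma$ and power-law random forcing is equivalent to the Gaussian invariant measure of the linear equation. The criterion is necessary and sufficient, holds in every dimension $d\ge2$, and includes the critical cases. For the ordinary three-dimensional equations, every stationary Leray solution has a marginal law equivalent to the Gaussian. In two dimensions with regular forcing the threshold is $\gamma=1/2$; equivalence was previously known for $\gamma>2/3$.

## 1. Introduction

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d\ge2$, with normalised measure. Let $H$ be the space of real, mean-zero, divergence-free $L^2$ vector fields, and let $\Pi$ be the projection onto $H$, with symbol $\Pi_\xi=I-\xi\xi^T/|\xi|^2$. Fix $\alpha,\gamma>0$ and put
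$$\Lambda=|\nabla|,\qquad A=\Lambda^{2\gamma},\qquad s=\alpha+\tfrac d2,\qquad B(u,v)=\Pi(u\cdot\nabla v).$$
With $W$ a cylindrical Wiener process on $H$, consider
$$du=-\big(Au+B(u,u)\big)\,dt+\sqrt2\,\Lambda^{\gamma-s}\,dW.\tag{1}$$
The linear equation has invariant measure $\mu=\mathcal N(0,\Lambda^{-2s})$. It is carried by $\mathcal X=\bigcap_{a<\alpha}\mathcal C^a$, where $\mathcal C^a$ is the closure in $B^a_{\infty,\infty}$ of the smooth fields in $H$.

A *solution* on $[0,\zeta)$, with $\zeta$ a stopping time, is an adapted process, locally bounded in $H$, whose Fourier coefficients are continuous and satisfy (1). For $\gamma>1/2$, each $x\in\mathcal X$ has a unique maximal solution that is continuous in every $\mathcal C^a$, $a<\alpha$. Its transition kernel is
$$P_T(x,E)=\mathbb P(T<\zeta,\ u_T\in E).$$
The problem is to decide whether these laws, and the invariant measures of (1), are equivalent to $\mu$.

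### Previous results

- Mattingly and Suidan [MS] proved equivalence for $d=2$ and $\gamma>1$ by their time-shifted Girsanov method. In dimension $d$ that method requires $\gamma>\frac12+\frac d4$.
- The best known result is due to Coe, Hairer and Tolomeo [CHT]. For $d=2$ they prove equivalence when $\gamma=1$, $\alpha>0$, and when $\frac23<\gamma\le1$, $\alpha>2-\gamma$. They ask how far this can be pushed. Their Remark 1.5 predicts absolute continuity for $\frac23<\gamma<1$ and $\alpha>2-2\gamma$.
- Hairer, Kusuoka and Nagoji [HKN] prove singularity for a class of singular SPDEs using a divergent statistic. As [CHT] explain, that statistic cancels for Navier–Stokes.
- For $d=3$, $\gamma=1$ and suitable nondegenerate noise, finite-dimensional projections have densities [DR], and the invariant measures of Markov selections are equivalent to one another [R1]. I know of no earlier comparison with a Gaussian measure in this case.

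The singularity theorem of Nikov and Tolomeo [NT] concerns a different problem, the unforced equation with random initial data.

### New results

**Theorem 1 (dichotomy).** *Let $d\ge2$, $\gamma>1/2$, $\alpha>0$, $x\in\mathcal X$ and $T>0$. If*
$$2\gamma+\min(\alpha,1)>1+\frac d2,\tag{$\star$}$$
*then $P_T(x,\cdot)$ and $\mu$ are equivalent. Otherwise they are mutually singular.*

For $d=2$ this proves the prediction of [CHT], extends it to all $\gamma>1/2$, and shows that the condition $\alpha>2-2\gamma$ is sharp. For $d=3$ and $\gamma=1$, equivalence holds exactly when $\alpha>1/2$.

The three-dimensional result survives possible blow-up. Set
$$z_t=\sqrt2\int_0^te^{-(t-t')A}\Lambda^{\gamma-s}\,dW_{t'}.$$
For $d=3$ and $\gamma=1$, call a global solution a *Leray solution* if $w=u-z$ lies a.s. in $L^\infty_{\rm loc}H\cap L^2_{\rm loc}H^1$ and, for a.e. $t_0$, almost surely for all $t\ge t_0$,
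$$\tfrac12\|w_t\|_{L^2}^2+\int_{t_0}^t\|\nabla w\|_{L^2}^2\le\tfrac12\|w_{t_0}\|_{L^2}^2+\int_{t_0}^t\langle u\cdot\nabla w,z\rangle .\tag{2}$$
Such solutions exist from every initial condition in $H$ when the noise has finite trace [R2], which here means $\alpha>1$.

**Theorem 2 (three dimensions).** *Let $d=3$, $\gamma=1$, $\alpha>1$, and let $u$ be any Leray solution. Then $\mu\ll\operatorname{Law}(u_T)$ for every $T>0$, and $\operatorname{Law}(u_T)\sim\mu$ for almost every $T$. In particular, the marginal law of every stationary Leray solution is equivalent to $\mu$.*

The next theorem also covers the quasilinear range $\gamma\le1/2$. Fix a smooth radial $\varphi$, supported in $\{1/2\le|\xi|\le2\}$, with $\sum_{N\in2^{\mathbb Z}}\varphi(\xi/N)^2=1$ for $\xi\ne0$. For $p\in\mathbb Z^d\setminus\{0\}$ define
$$U_{N,p}(u)=\frac{iN^{2\alpha+2\gamma-2}}{c_*|p|^2}\sum_k\varphi(k/N)^2\,(p\cdot k)\,\big(\hat u(k+p)\cdot\overline{\hat u(k)}\big)\,k,$$
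$$c_*=\big(s(d-1)-1\big)\int\varphi(\xi)^2\,\xi_1^2\xi_2^2\,|\xi|^{-2s-2-2\gamma}\,d\xi>0 .$$

**Theorem 3 (small scales determine large scales).** *Let $0<\gamma\le d/4$ and $\alpha>1$. Let $u$ be a solution on $[0,\zeta)$ that is locally bounded in $\mathcal C^{1+\varepsilon}$ for some $\varepsilon>0$. For every $T>0$ and $p\neq0$,*
$$\frac1n\sum_{j=1}^nU_{16^j,p}(u_T)\longrightarrow\hat u_T(p)\quad\text{in probability on }\{T<\zeta\}.$$
*Moreover, $\mathbb P(T<\zeta,\ u_T\in\cdot)$ is singular with respect to $\mu$.*

**Corollary 4 (two dimensions).** *Let $d=2$.*

1. *If $\frac12<\gamma\le1$ and $\alpha>2-\gamma$, then (1) has a unique invariant measure, and it is equivalent to $\mu$.*
2. *If $0<\gamma\le\frac12$ and $\alpha>1$, every stationary solution that is locally bounded in some $\mathcal C^{1+\varepsilon}$ has marginal law singular to $\mu$. Such solutions exist when $\alpha>3+\gamma$.*

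### Method

The starting point is the approach of Pasemann and Stannat [PS], following Cialenco and Glatt-Holtz [CG], to drift estimation. The nonlinear contribution to the solution has excess regularity, and direct and inverse Poincaré inequalities convert this into a power of the spectral cutoff. High-frequency statistics then obey the Gaussian law of large numbers, and a consistent estimator proves singularity of laws.

We apply this idea to a single snapshot instead of a trajectory. In Theorem 3 the "parameter" being estimated is the large-scale flow itself.

For equivalence, the same conversion bounds the cost of a coupling whose cutoff tends to infinity at the terminal time. We couple to a modified equation that preserves $\mu$, an idea due to [CHT]. Controlling low modes while dissipation damps the others is the Foias–Prodi mechanism familiar from asymptotic coupling; see [GMR]. The growing cutoff makes the coupling exact. It also avoids the smoothing estimate for the Jacobian that restricts [CHT] to $\gamma>2/3$.

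## 2. Preliminaries

Write $\Delta_N=\varphi(D/N)$ and $S_N=\chi(D/N)$, where $\chi$ is smooth and radial, equals $1$ for $|\xi|\le1$, and vanishes for $|\xi|\ge2$. Put
$$|f|_{\sigma,p}=\sup_{N\text{ dyadic}}N^\sigma\|\Delta_Nf\|_{L^p},\qquad \|f\|_{\mathcal C^\sigma}=|f|_{\sigma,\infty},\qquad\langle f,g\rangle=\int f\cdot\bar g.$$
We use the standard bounds
$$\|\Delta_Ne^{-tA}f\|_{L^p}\lesssim e^{-ctN^{2\gamma}}\|\Delta_Nf\|_{L^p},\qquad\|S_Nf\|_{H^b}\lesssim N^{b-a}\|f\|_{\mathcal C^a}\quad(a<b).\tag{3}$$
For $a<\alpha$, the process $z$ is continuous in $\mathcal C^a$, and $\sup_{t\le T}\|z_t\|_{\mathcal C^a}$ has all moments.

Let $\gamma>1/2$ and $0<a<\alpha$. Call $F$ *admissible* if $F(u)=F(u,u)$ for a bounded bilinear map $\mathcal C^a\times\mathcal C^a\to\mathcal C^{a-1}$. For example, $-B$ is admissible.

Since $\|e^{-tA}\|_{\mathcal C^{a-1}\to\mathcal C^a}\lesssim t^{-1/(2\gamma)}$, Picard iteration gives a pathwise unique maximal solution of (1) with $F$ in place of $-B$. Its norm blows up at its lifetime if the lifetime is finite. Denote its kernel by $P^F_T$. For $F=-B$, bootstrapping shows that the solution enters $\mathcal X$ immediately and that its lifetime does not depend on $a$.

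An *annular symbol* is a smooth, possibly matrix-valued function compactly supported in $\mathbb R^d\setminus\{0\}$.

**Lemma 5.** *Let $m$ be an annular symbol and let $\operatorname{div}b=0$. For $p\in[2,\infty]$ and $\sigma_1,\sigma_2\in(0,1)$,*
$$\|[m(D/N),b\cdot\nabla]f\|_{L^p}\lesssim\|\nabla b\|_{L^\infty}\|f\|_{L^p},\tag{4}$$
$$\|[m(D/N),b\cdot\nabla]f\|_{L^{p/2}}\lesssim N^{1-\sigma_1-\sigma_2}|b|_{\sigma_1,p}|f|_{\sigma_2,p}.\tag{5}$$
*For a fixed support, the constants are bounded by a multiple of $\|m\|_{C^{d+3}}$.*

*Proof.* Let $\check m_N$ be the kernel of $m(D/N)$ on $\mathbb R^d$. The commutator at $x$ equals
$$\sum_i\int\partial_i\check m_N(y)\,\big(b_i(x-y)-b_i(x)\big)f(x-y)\,dy .$$
This gives (4). The commutator annihilates constants, so, as in [CET], we may replace $f(x-y)$ by $f(x-y)-f(x)$. Then (5) follows from $\|f(\cdot-y)-f\|_{L^p}\lesssim|y|^\sigma|f|_{\sigma,p}$. ∎

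We also use the splitting
$$u^-=S_{N/16}u,\qquad u^+=u-u^-.\tag{6}$$
Both $u^-$ and $u^-\cdot\nabla u^-$ contain only frequencies $|k|<N/4$.

## 3. Equivalence

### 3.1 A comparison principle

**Proposition 6.** *Let $\gamma>1/2$ and $0<a<\alpha$, and let $F,G$ be admissible on $X=\mathcal C^a$. Suppose that*
$$\|F(u)-G(u)\|_{\mathcal C^\beta}\lesssim\|u\|_X^2,\qquad\beta\le a,\qquad\beta+\gamma>b:=\max(s-\gamma,\alpha).$$
*Then $P_T^F(x,\cdot)\sim P_T^G(y,\cdot)$ for all $x,y\in X$ and $T>0$.*

*Proof.* By symmetry it suffices to prove $P_T^F(x,\cdot)\ll P_T^G(y,\cdot)$. Let $u$ solve the $F$-equation from $x$. Fix $R>\|x\|_X+\|y\|_X$ and set
$$\tau=T\wedge\inf\{t:\|u_t\|_X\ge R\},\qquad Z_t=F(u_t)-G(u_t),\qquad\eta=\beta+2\gamma-a>0 .$$
Fix $0<\kappa<2(\beta+\gamma-b)$, and note that $\kappa<2\gamma$. For $q\in(0,1)$ put
$$t_n=T(1-q^n),\qquad\delta_n=t_{n+1}-t_n,\qquad N_n=\delta_n^{-1/(2\gamma-\kappa)}.$$
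Taking $q$ close to $1$ makes $\delta_0=\max_n\delta_n$ as small as we wish.

*Step 1: the control.* For $t<\tau$ define adapted processes $r$ and $h$, one interval at a time, by $r_0=x-y$ and
$$\partial_tr=-Ar+G(u)-G(u-r)+Z-h,$$
$$h_t=S_{N_n}Z_t+\delta_n^{-1}e^{-(t-t_n)A}S_{N_n}r_{t_n},\qquad t_n\le t<t_{n+1}.$$
Then $v=u-r$ solves the $G$-equation from $y$ with the additional drift $h$. On the $n$th interval,
$$r_t=e^{-(t-t_n)A}\Big(1-\frac{t-t_n}{\delta_n}S_{N_n}\Big)r_{t_n}+\int_{t_n}^te^{-(t-t')A}\big[(1-S_{N_n})Z+G(u)-G(u-r)\big]dt'.$$

*Step 2: decay of $r$.* Let $m_n$ be the supremum of $\|r_t\|_X$ over $[t_n,t_{n+1}]\cap[0,\tau)$. By (3), the following bounds hold in $X$, with constants independent of $q$ and $n$.

- The first term is at most $C\|r_{t_n}\|_X$. At $t=t_{n+1}$ it is at most $Ce^{-cN_n^\kappa}\|r_{t_n}\|_X$, because $\delta_nN_n^{2\gamma}=N_n^\kappa$.
- The contribution of $Z$ is at most $CR^2\sup_{M\ge N_n/2}M^{a-\beta-2\gamma}\le C_RN_n^{-\eta}$.
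- The remaining term is at most $C\delta_n^{1-1/(2\gamma)}(R+m_n)m_n$.

Fix $q$ so that $\delta_0$ is sufficiently small in terms of $R$. If $\|r_{t_n}\|_X\le R$, a continuity argument shows that $r$ exists throughout this interval and that
$$m_n\le C_R\big(\|r_{t_n}\|_X+N_n^{-\eta}\big).$$
If also $t_{n+1}<\tau$, then
$$\|r_{t_{n+1}}\|_X\le\varepsilon_n\|r_{t_n}\|_X+C_RN_n^{-\eta}\le R,$$
where the $\varepsilon_n\le1/2$ are deterministic and tend to $0$. By induction, $r$ exists on $[0,\tau)$. Since $N_{n+1}/N_n$ is constant and $\varepsilon_n\to0$, the recursion gives
$$m_n\lesssim N_n^{-\eta}\tag{7}$$
with a deterministic constant.

*Step 3: the cost.* Set $h=0$ from time $\tau$ on. By (3) and (7),
$$\int_{t_n}^{t_{n+1}}\|h_t\|_{H^b}^2\,dt\lesssim\delta_nN_n^{2(b-\beta)}+\delta_n^{-1}N_n^{2(b-a-\eta)}\lesssim N_n^{2(b-\beta-\gamma)+\kappa}.$$
This is summable in $n$. Hence $\int_0^T\|h_t\|_{H^{s-\gamma}}^2dt$ is bounded by a deterministic constant. By Girsanov's theorem,
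$$\widetilde W=W+2^{-1/2}\int_0^\cdot\Lambda^{s-\gamma}h_t\,dt$$
is a cylindrical Wiener process under a probability measure $\mathbb Q\sim\mathbb P$.

The maximal solution $\tilde v$ of the $G$-equation from $y$, driven by $\widetilde W$, agrees with $v$ before $\tau$. Consider the event that $u$ exists on $[0,T]$ with norm below $R$. On this event, (7) shows that $\tilde v$ is bounded on $[0,T)$, hence survives past $T$, and that $\tilde v_T=u_T$. Therefore $P_T^G(y,E)=0$ implies
$$\mathbb P\Big(T<\zeta,\ u_T\in E,\ \sup_{t\le T}\|u_t\|_X<R\Big)=0.$$
Let $R\to\infty$. ∎

### 3.2 A nearby equation that preserves $\mu$

We use a dyadic variant of the twisted nonlinearity of [CHT]:
$$G(u)=-\sum_{N\text{ dyadic}}\Pi\Lambda^{-s}\Delta_N\big(u\cdot\nabla\Lambda^s\Delta_Nu\big).$$

**Lemma 7.** *Let $\gamma>1/2$ and $0<a<\alpha$, with $a\ne1$. Then $G$ is admissible,*
$$\|B(u,u)+G(u)\|_{\mathcal C^{\min(a,2a-1)}}\lesssim\|u\|_{\mathcal C^a}^2,\tag{8}$$
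*and $\int P_T^G(y,\cdot)\,\mu(dy)=\mu$.*

*Proof.* The $N$th summand is localised at frequency $N$. As a bilinear expression in $(u,v)$, its supremum norm is $\lesssim N^{1-a}\|u\|_{L^\infty}\|v\|_{\mathcal C^a}$. Thus $G$ is admissible.

Since $\sum_N\Delta_N^2=1$ on mean-zero fields,
$$B(u,u)+G(u)=\sum_N\Pi\Lambda^{-s}\Delta_N[\Lambda^s\Delta_N,u\cdot\nabla]u .$$
For $a<1$, (5) gives (8). For $a>1$, use (6) to write
$$[\Lambda^s\Delta_N,u\cdot\nabla]u=[\Lambda^s\Delta_N,u\cdot\nabla]u^++\Lambda^s\Delta_N(u^+\cdot\nabla u^-).$$
By (4), its supremum norm is $\lesssim N^s\|\nabla u\|_{L^\infty}\|u^+\|_{L^\infty}\lesssim N^{s-a}\|u\|_{\mathcal C^a}^2$. This again gives (8).

For invariance, put $G_M(v)=S_MG(S_Mv)$, a vector field on finitely many modes. Antisymmetry of transport gives $\langle G_M(v),\Lambda^{2s}v\rangle=0$. The field $G_M$ is quadratic and commutes with translations. Its divergence is therefore a translation-invariant linear functional of $v$, and so vanishes on mean-zero fields.

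It follows that the finite-dimensional diffusion with drift $-Av+G_M(v)$ does not explode and preserves the corresponding marginal of $\mu$. The other modes are independent Ornstein–Uhlenbeck processes. Hence the solution $v^M$ of the $G_M$-equation, started from an independent $v_0$ of law $\mu$, is stationary.

We remove the cutoff by the standard invariant-measure argument; compare [DD]. For large $\ell$, Duhamel's formula and Hölder's inequality give
$$\sup_{t\le T}\|v^M_t\|_{\mathcal C^a}\lesssim\|v_0\|_{\mathcal C^a}+\sup_{t\le T}\|z_t\|_{\mathcal C^a}+\Big(\int_0^T\|v_t^M\|_{\mathcal C^a}^{2\ell}dt\Big)^{1/\ell}.$$
By stationarity, the expectation of the right side is bounded uniformly in $M$.

The bilinear maps $G_M$ are uniformly bounded, and $G_M(v)\to G(v)$ in $\mathcal C^{a-1}$ for each $v\in\mathcal C^a$. Thus $v^M$ converges to the solution $v$ of the $G$-equation, locally uniformly before its lifetime. Fatou's lemma shows that $v$ cannot blow up by time $T$. Consequently $v_T=\lim_M v_T^M$ has law $\mu$. ∎

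### 3.3 Proof of equivalence in Theorem 1

As $a\uparrow\alpha$, the exponent in (8) tends to $\beta_*=\alpha-1+\min(\alpha,1)$. Condition $(\star)$ says exactly that $\beta_*+\gamma>s-\gamma$.

We also have $\beta_*+\gamma>\alpha$. This is immediate if $\gamma\ge1$, and follows from $s-\gamma>\alpha$ if $\gamma<1$.

For $a$ close to $\alpha$, Proposition 6 therefore gives $P_T(x,\cdot)\sim P_T^G(y,\cdot)$ for every $y$. Integrating over $y$ against $\mu$ gives $P_T(x,\cdot)\sim\mu$. ∎

## 4. Proof of Theorem 3

Fix $R$, and let
$$\Omega_t=\Big\{t<\zeta,\ \sup_{t'\le t}\|u_{t'}\|_{\mathcal C^{1+\varepsilon}}\le R\Big\}.$$
These events are adapted and decrease in $t$. Since $\Omega_T\uparrow\{T<\zeta\}$ as $R\to\infty$, it suffices to work on $\Omega_T$. Constants may depend on $R$.

**Step 0: an identity for quadratic statistics.** Let $m$ be a matrix symbol supported in $\{1/2\le|\xi|\le2\}$. Fix $j\in\mathbb Z^d$, let $N\ge4|j|$, and put $K=m(D/N)e^{-ij\cdot x}$. Thus
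$$\widehat{Kf}(k)=m(k/N)\hat f(k+j).$$
Define
$$\mathcal T(K,u)=\langle K(u\cdot\nabla u),u\rangle+\langle Ku,u\cdot\nabla u\rangle .$$
Both $K$ and $K^*$ annihilate frequencies below $N/4$. By (6) and integration by parts,
$$\mathcal T(K,u)=\langle\mathcal L(K;u,u^-)u^+,u^+\rangle,\tag{9}$$
where
$$\mathcal L(K;b,c)=[K,b\cdot\nabla]+K(\nabla c)+(\nabla c)^TK,\qquad(\nabla c)f=f\cdot\nabla c.$$
Since $[e^{-ij\cdot x},b\cdot\nabla]=i(j\cdot b)e^{-ij\cdot x}$, estimate (4) gives
$$\|\mathcal L(K;b,c)\|_{L^2\to L^2}\lesssim_j\|m\|_{C^{d+3}}\big(\|b\|_{W^{1,\infty}}+\|c\|_{W^{1,\infty}}\big).\tag{10}$$

For $\theta\ge0$ let $K^\theta=\Pi e^{-\theta N^{-2\gamma}A}Ke^{-\theta N^{-2\gamma}A}\Pi$. It has the same form as $K$, with symbol
$$e^{-\theta(|\xi|^{2\gamma}+|\xi+j/N|^{2\gamma})}\,\Pi_\xi\, m(\xi)\,\Pi_{\xi+j/N}.$$
Every derivative of this symbol is $O(e^{-c\theta})$, uniformly in $N$.

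Write $\Theta=tN^{2\gamma}$ and $t_\theta=t-\theta N^{-2\gamma}$. Apply Itô's formula to $t'\mapsto\langle K^{(t-t')N^{2\gamma}}u_{t'},u_{t'}\rangle$, which involves finitely many modes. On $\Omega_t$,
$$\langle Ku_t,u_t\rangle=\langle K^\Theta u_0,u_0\rangle+\operatorname{tr}\big((K^0-K^\Theta)\Lambda^{-2s}\big)-N^{-2\gamma}\int_0^\Theta\mathcal T(K^\theta,u_{t_\theta})\,d\theta+M_N.\tag{11}$$
By locality we may insert $1_{\Omega_{t'}}$ in the integrand of the stochastic integral $M_N$. It is then defined on the whole probability space, and
$$\mathbb E|M_N|^2\lesssim N^{-2s}\int_0^\Theta e^{-c\theta}\,\mathbb E\big[1_{\Omega_{t_\theta}}\|u^+_{t_\theta}\|_{L^2}^2\big]\,d\theta .\tag{12}$$
It involves only noise modes with $N/4\le|k|\le9N/4$.

For $t$ bounded away from $0$, the terms containing $K^\Theta$ and the contributions of $\theta>\Theta/2$ decay faster than any power of $N$. We discard them below.

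**Step 1: the sharp energy bound.** We claim that for every $t_1>0$,
$$\sup_{t_1\le t\le T}\mathbb E\big[1_{\Omega_t}\|u_t^+\|_{L^2}^2\big]\lesssim N^{-2\alpha}.\tag{13}$$
The bound with $N^{-2}$ holds by the definition of $\Omega_t$. Suppose it holds with $N^{-2\sigma}$ for every $t_1>0$, where $1\le\sigma\le\alpha$. Taking $K=\Delta_N^2$ in (9)–(12) gives
$$\mathbb E\big[1_{\Omega_t}\|\Delta_Nu_t\|_{L^2}^2\big]\lesssim N^{-2\alpha}+N^{-2\sigma-2\gamma}+N^{-s-\sigma}.$$
Here $s+\sigma\ge2\sigma+d/2\ge2\sigma+2\gamma$. Summing over dyadic blocks improves $\sigma$ to $\min(\alpha,\sigma+\gamma)$. Finitely many iterations prove (13).

**Step 2: a law of large numbers.** Multiply (11) by $N^{2\alpha}$. By (13), the nonlinear term is $O(N^{-2\gamma})$ and the martingale is $O(N^{-d/2})$ in $L^1(\Omega_t)$. The trace vanishes if $j\ne0$ and is a Riemann sum if $j=0$. Thus
$$N^{2\alpha}\langle m(D/N)e^{-ij\cdot x}u_t,u_t\rangle\longrightarrow1_{j=0}\int\operatorname{tr}\big(m(\xi)\Pi_\xi\big)|\xi|^{-2s}d\xi\tag{14}$$
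in $L^1(\Omega_T)$, uniformly for $t\in[T/2,T]$.

**Step 3: the next order.** Take $j=p$, $t=T$ and $m=gI$, where
$$g(\xi)=\varphi(\xi)^2(p\cdot\xi)(e\cdot\xi),\qquad e\in\mathbb R^d.$$
We compute the limit of $N^{2\alpha}\mathcal T(K^\theta,u_{t_\theta})$ in $L^1(\Omega_T)$ for fixed $\theta$.

The symbol of $K^\theta$ converges with all derivatives to
$$m_\theta(\xi)=h(\xi)\Pi_\xi,\qquad h=g\,e^{-2\theta|\xi|^{2\gamma}}.$$
By (10) and (13), replacing the symbol by $m_\theta$ costs $o(1)$. For fixed $L$ and $N\ge16L$, replacing both coefficients $u$ and $u^-$ of $\mathcal L$ in (9) by $S_Lu$ costs $O(L^{-\varepsilon})$.

Expand $S_Lu$ into modes $b=ve^{il\cdot x}$, where $v\cdot l=0$. The operator $\mathcal L(m_\theta(D/N)e^{-ip\cdot x};b,b)$ has the form in Step 0, with $j=p-l$ and symbol
$$i\Big[(v\cdot p)m_\theta(\xi)+(v\cdot\xi)N\big(m_\theta(\xi)-m_\theta(\xi-\tfrac lN)\big)+m_\theta(\xi)vl^T+lv^Tm_\theta(\xi-\tfrac lN)\Big].$$
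This converges uniformly to
$$i\big[(v\cdot p)m_\theta+(v\cdot\xi)(l\cdot\nabla)m_\theta+m_\theta vl^T+lv^Tm_\theta\big].$$
The expression is linear in $v$, which is bounded on $\Omega_T$, so (14) applies componentwise. Only $l=p$ survives. For that mode and $L\ge|p|$, the coefficient $\hat u_{t_\theta}(p)$ converges to $v:=\hat u_T(p)$.

Use $v\cdot p=0$, $\operatorname{tr}\Pi_\xi=d-1$ and $\operatorname{tr}((\partial\Pi_\xi)\Pi_\xi)=0$. Letting $N\to\infty$ and then $L\to\infty$ gives the limit
$$i\int\Big[(d-1)(v\cdot\xi)(p\cdot\nabla h)-2h\,\frac{(v\cdot\xi)(p\cdot\xi)}{|\xi|^2}\Big]|\xi|^{-2s}d\xi .$$
After integration by parts this equals
$$2i\big(s(d-1)-1\big)\int h(\xi)(v\cdot\xi)(p\cdot\xi)|\xi|^{-2s-2}d\xi .$$

By (10) and (13), the $L^1(\Omega_T)$ norms are bounded by $Ce^{-c\theta}$, so we may integrate this limit in $\theta$. We have $\int_0^\infty h\,d\theta=g/(2|\xi|^{2\gamma})$. By rotational symmetry and $v\cdot p=0$, the result is $ic_*|p|^2(e\cdot v)$.

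Now multiply (11) by $iN^{2\alpha+2\gamma}/(c_*|p|^2)$. We obtain
$$e\cdot U_{N,p}(u_T)=e\cdot\hat u_T(p)+\widetilde M_N+o(1)\quad\text{in }L^1(\Omega_T),\tag{15}$$
where, by (12) and (13),
$$\mathbb E|\widetilde M_N|^2\lesssim N^{4\alpha+4\gamma}N^{-2s-2\alpha}=N^{4\gamma-d}\le1 .$$

**Step 4: averaging over scales.** For $N=16^j$, the stochastic integrals $\widetilde M_N$ use disjoint sets of noise modes. They are therefore orthogonal, and their Cesàro averages tend to $0$ in $L^2$. With (15), this proves the stated convergence, including at $\gamma=d/4$.

Under $\mu$, the variables $U_{16^j,p}$ are centred, because $p\ne0$, and independent for large $j$. Wick's formula bounds their variances by
$$CN^{4\alpha+4\gamma}N^{d-4s}=CN^{4\gamma-d}.$$
Their averages therefore tend to $0$ in $L^2(\mu)$.

Choose a subsequence along which both convergences hold almost surely. Let $E$ be the set of fields $u$ for which the averages along this subsequence tend to $\hat u(p)$. Then $u_T\in E$ a.s. on $\{T<\zeta\}$. On the other hand $\mu(E)=0$, because $\hat u(p)\ne0$ for $\mu$-a.e. $u$. ∎

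## 5. Singularity for rough forcing

When $\alpha>1$, failure of $(\star)$ means $\gamma\le d/4$, and Theorem 3 applies. To finish Theorem 1, assume
$$\gamma>\tfrac12,\qquad0<\alpha\le1,\qquad\alpha+2\gamma\le1+\tfrac d2 .$$
Here we use a cubic statistic.

**Step 1: the statistic.** In the first two coordinates take
$$\xi_1^0=(3,0),\quad\xi_2^0=(0,4),\quad\xi_3^0=(-3,-4),$$
$$e_1=(0,1),\quad e_2=(1,0),\quad e_3=(4,-3).$$
Let $m_i(\xi)=\psi_i(\xi)\Pi_\xi e_i$. Here $\psi_i\ge0$ is a smooth bump, positive at $\xi^0_i$, with small support contained in $\{2<|\xi|<6\}$. Define scalar fields $J_iu$ and a cubic form by
$$\widehat{J_iu}(k)=e^{-\theta|k/N|^{2\gamma}}m_i(k/N)\cdot\hat u(k),\qquad\Gamma_N^\theta(u)=\int J_1u\,J_2u\,J_3u.$$
Our statistic is $Y_N=N^{4\alpha+2\gamma-1}\Gamma_N^0$.

We use the following consequence of Wick's formula, valid under $\mu$ and for $z_t$.

> **(W)** Consider a trilinear sum of Fourier coefficients over $k_1+k_2+k_3=l$, with $|k_i|\asymp N$, bounded deterministic weights, and no two $k_i$ opposite. It is centred and has $L^2$ norm $O(N^{d-3s})$.

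In particular,
$$\|Y_N\|_{L^2(\mu)}^2\lesssim N^{2\alpha+4\gamma-2-d}\le1.$$
By independence, the Cesàro averages of $Y_{16^j}$ tend to $0$ in $L^2(\mu)$. We show that, evaluated at $u_T$, they tend to a nonzero constant.

**Step 2: splitting and Itô's formula.** Choose $a\in(0,\alpha)$ and $\sigma$ with
$$\alpha<\sigma\le\min\big(a+2\gamma-1,\ \alpha+\tfrac d4\big),$$
and with $\sigma<1$ if $\alpha<1$. Define $\Omega_t$ as in Section 4, now using the $\mathcal C^a$ norm.

Write $u=z+w$. Duhamel's formula and (3) give the excess regularity
$$\|w_t\|_{\mathcal C^\sigma}\lesssim1\quad\text{on }\Omega_t,\qquad T/2\le t\le T.\tag{16}$$

Since $\int u\cdot\nabla(J_1u\,J_2u\,J_3u)=0$, the derivative of $\Gamma^\theta_N$ at $u$ in the direction $B(u,u)$ is $\Phi^\theta(u):=\Phi^\theta(u,u,u,u)$, where
$$\Phi^\theta(v_1,v_2,v_3,v_4)=\sum_{(i,j,l)\text{ cyclic}}\int\big([J_i,v_1\cdot\nabla]v_2\big)\,J_jv_3\,J_lv_4 .$$
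By (5), for $\sigma_1,\dots,\sigma_4\in(0,1)$,
$$|\Phi^\theta(v_1,\dots,v_4)|\lesssim e^{-c\theta}N^{1-\sum\sigma_i}\prod_i|v_i|_{\sigma_i,4}.\tag{17}$$

Let $\Theta=TN^{2\gamma}$. Itô's formula gives, on $\Omega_T$,
$$\Gamma_N^0(u_T)=\Gamma_N^\Theta(x)-N^{-2\gamma}\int_0^\Theta\Phi^\theta(u_{T-\theta N^{-2\gamma}})\,d\theta+M_N.\tag{18}$$
There is no Itô correction, because contracting two factors forces the third frequency to be zero. We localise the integrand of $M_N$ as before. The initial term and the range $\theta>\Theta/2$ are again negligible.

For $t\ge T/2$, Gaussianity of $z$ and (16) give
$$\mathbb E\big[1_{\Omega_t}\|J_iu_t\|_{L^4}^4\big]\lesssim e^{-c\theta}N^{-4\alpha}.$$
Hölder's inequality and Itô's isometry then yield
$$\mathbb E|M_N|^2\lesssim N^{-2s-4\alpha}.\tag{19}$$

**Step 3: reduction to a Gaussian mean.** Let $\Xi$ be the supremum of $|\Phi^\theta(v_1,\dots,v_4)|$ over $v\in H$ with $|v|_{\sigma,4}\le1$, and over all choices $v_i\in\{z_t,v\}$ containing at least one $v$. We claim that for some $\eta>0$, uniformly in $t\le T$,
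$$\|\Xi\|_{L^2(\mathbb P)}\lesssim e^{-c\theta}N^{1-4\alpha-\eta}.\tag{20}$$

If $\alpha<1$, apply (17) with exponent $\sigma$ for $v$ and exponents close to $\alpha$ for $z_t$.

If $\alpha=1$, put $L=N^{1/4}$ and split $v=S_Lv+(1-S_L)v$. By (17), with all exponents equal to $1-\epsilon$, terms containing $(1-S_L)v$ contribute $O(e^{-c\theta}N^{-3+4\epsilon}L^{1-\sigma})$. This suffices for small $\epsilon$.

For large $N$, frequency localisation leaves only $\Phi^\theta(S_Lv,z_t,z_t,z_t)$ and $\Phi^\theta(z_t,S_Lv,z_t,z_t)$. Expand $S_Lv$ into $O(L^d)$ modes with bounded coefficients. Each mode produces a sum as in (W), with weights $O(e^{-c\theta}L)$. The total is at most
$$Ce^{-c\theta}L^{d+1}N^{d-3s}=Ce^{-c\theta}N^{-3-(d-1)/4}.$$
This proves (20).

By (16), $|\Phi^\theta(u_t)-\Phi^\theta(z_t)|\lesssim\Xi$ on $\Omega_T$ for $t\ge T/2$. Bernstein's inequality gives $|v|_{\sigma,4}\lesssim\|v\|_{H^s}$. Since the covariance of $z_t$ is at most $\Lambda^{-2s}$, the Gaussian Poincaré inequality gives $\operatorname{Var}\Phi^\theta(z_t)\lesssim\mathbb E\,\Xi^2$. Therefore
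$$N^{4\alpha-1}\,\mathbb E\big[1_{\Omega_T}|\Phi^\theta(u_t)-\mathbb E\Phi^\theta(z_t)|\big]\lesssim e^{-c\theta}N^{-\eta}.\tag{21}$$

**Step 4: the mean is nonzero.** Apply Wick's formula to
$$\Phi^\theta(z)=\sum_{\rm cyclic}\int J_i(z\cdot\nabla z)\,J_jz\,J_lz.$$
The two factors inside $J_i$ cannot pair with each other, since $J_i$ annihilates frequency zero. The other two pairings give Riemann sums. Thus $N^{4\alpha-1}\mathbb E\Phi^\theta(z_t)$ is $O(e^{-c\theta})$ and converges, uniformly for $t\in[T/2,T]$, to $iI(\theta)$, where
$$I(\theta)=\int_{\xi_1+\xi_2+\xi_3=0}\ \prod_{j}\frac{e^{-\theta|\xi_j|^{2\gamma}}}{|\xi_j|^{2s}}\ \sum_i|\xi_i|^{2s}\lambda_i\ d\xi_1\,d\xi_2 .$$
Here $m_i=m_i(\xi_i)$ and, for $\{i,j,l\}=\{1,2,3\}$,
$$\lambda_i=(m_j\cdot\xi_i)(m_i\cdot m_l)+(m_l\cdot\xi_i)(m_i\cdot m_j).$$

Remove the common factor $\psi_1\psi_2\psi_3$. At the chosen triad, $(\lambda_1,\lambda_2,\lambda_3)=(-9,16,-7)$, so
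$$\sum_i|\xi_i^0|^{2s}\lambda_i=16\cdot16^s-9\cdot9^s-7\cdot25^s<0 .$$
The inequality is strict convexity of $x^s$: we have $s>1$ and $16=\frac9{16}\cdot9+\frac7{16}\cdot25$. If the supports of the $\psi_i$ are small enough, it follows that $I(\theta)<0$ for every $\theta$.

Combining (18), (19) and (21) gives
$$Y_N(u_T)=-i\int_0^\infty I(\theta)\,d\theta+\widetilde M_N+o(1)\quad\text{in }L^1(\Omega_T),$$
with $\mathbb E|\widetilde M_N|^2\lesssim N^{2\alpha+4\gamma-2-d}\le1$. For $N=16^j$ the martingale terms use disjoint noise modes and are orthogonal.

The Cesàro averages of $Y_{16^j}(u_T)$ therefore converge in probability on $\{T<\zeta\}$ to a nonzero constant. Under $\mu$ they converge to $0$. Passing to a subsequence along which both convergences are almost sure proves singularity. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

For almost every $t_0$, almost surely, (2) holds from $t_0$ and $w_{t_0}\in H^1$. In particular $u_{t_0}\in L^6$. Call such times *good*.

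The estimate
$$\|e^{t\Delta}\Pi\operatorname{div}f\|_{L^6}\lesssim t^{-3/4}\|f\|_{L^3}$$
gives a pathwise local mild solution $u'$ from $u_{t_0}$, driven by the same noise and continuous in $L^6$. By parabolic bootstrapping, it is continuous in every $\mathcal C^a$, $a<\alpha$, at times after $t_0$.

We apply the Prodi–Serrin weak–strong argument. Since $u'\otimes u'$ is locally bounded in $L^2$, the field $w'=u'-z$ lies locally in $L^2H^1\cap H^1H^{-1}$ and satisfies (2) with equality. Add the energy relations for $w$ and $w'$, and subtract the equation for $\langle w,w'\rangle$. For $r=u-u'$ this gives
$$\tfrac12\|r_t\|_{L^2}^2+\int_{t_0}^t\|\nabla r\|_{L^2}^2\le\int_{t_0}^t\langle r\cdot\nabla r,u'\rangle\le C\int_{t_0}^t\|u'\|_{L^6}\|r\|_{L^2}^{1/2}\|\nabla r\|_{L^2}^{3/2}.$$
Young's and Gronwall's inequalities show that $u=u'$ as long as $u'$ exists.

Let $O$ be the random open set of times near which $u$ is continuous in every $\mathcal C^a$, $a<\alpha$. Almost surely, almost every time is the left endpoint of an open interval contained in $O$. Only countably many such endpoints lie outside $O$, since each is the left endpoint of a component of $O$. Thus $O$ has full measure. By Fubini's theorem, $\mathbb P(T\in O)=1$ for almost every $T$.

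Condition $(\star)$ holds here, since it reads $3>5/2$. Take $T$ with $\mathbb P(T\in O)=1$, and suppose $\mu(E)=0$. Pathwise uniqueness of mild solutions, independence of the noise increments, and Theorem 1 give
$$\mathbb P(u_T\in E)\le\sum_{q\in\mathbb Q\cap(0,T)}\mathbb P\big([q,T]\subset O,\ u_T\in E\big)\le\sum_q\mathbb E\big[1_{u_q\in\mathcal X}P_{T-q}(u_q,E)\big]=0 .$$

Conversely, let $T>0$ be arbitrary and suppose $\mu(E)>0$. Choose a good $t_0<T$ with $\mathbb P(t_0\in O)=1$. Weak–strong uniqueness and Theorem 1 give
$$\mathbb P(u_T\in E)\ge\mathbb E\,P_{T-t_0}(u_{t_0},E)>0 .$$
This proves the theorem. ∎

## 7. Proof of Corollary 4

**Part 1.** For $\frac12<\gamma\le1$ and $\alpha>2-\gamma$, [CHT, Proposition 2.1] gives global solutions and an invariant probability measure on $\mathcal C^a$, $0<a<\alpha$. Any invariant measure $\rho$ is carried by $\mathcal X$. Since $\alpha>1$, condition $(\star)$ holds, and
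$$\rho=\int P_1(x,\cdot)\,\rho(dx)\sim\mu.$$
Distinct ergodic invariant measures are mutually singular, so $\rho$ is unique.

**Part 2.** Singularity follows from Theorem 3. For existence we follow the method of Constantin, Glatt-Holtz and Vicol [CGV].

Let $\alpha>3+\gamma$, so that the noise is Hilbert–Schmidt into $H^3$. Replace $A$ by $A+\nu\Lambda^2$, with $0<\nu\le1$. The standard viscous theory [KS] gives a stationary solution in $H^3$ with finite moments. We bound its vorticity $\omega$ uniformly in $\nu$.

For even $p$ and mean-zero $\omega$, [CGV] prove
$$\int\omega^{p-1}A\omega\ge c_p\|\omega\|_{L^p}^p.$$
Transport conserves $L^p$ norms. Itô's formula and stationarity therefore give $\mathbb E\|\omega\|_{L^p}^p\le C_p$ for every even $p$. Hence all moments of each $L^p$ norm, $p<\infty$, are bounded.

Choose $p>1/\gamma$, and define $q$ by $1/p+2/q=1$. The Calderón–Zygmund and Gagliardo–Nirenberg inequalities give
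$$|\langle\Delta(u\cdot\nabla\omega),\Delta\omega\rangle|\lesssim\int\big(|\nabla u||\nabla^2\omega|+|\nabla^2u||\nabla\omega|\big)|\nabla^2\omega|\lesssim\|\omega\|_{L^p}\|\nabla^2\omega\|_{L^q}^2 .$$
Since $H^{1/p}\subset L^q$ and $1/p<\gamma$, interpolation and Young's inequality bound this by $\frac12\|\omega\|_{H^{2+\gamma}}^2+C\|\omega\|_{L^p}^\ell$ for some finite $\ell$.

Itô's formula and stationarity now bound $\mathbb E\|\omega\|_{H^{2+\gamma}}^2$. The Burkholder–Davis–Gundy inequality then bounds $\mathbb E\sup_{t\le T}\|u_t\|_{H^3}^2$. Both bounds are uniform in $\nu$.

Together with the time regularity supplied by the equation, this gives tightness in $C([0,\infty);H^{5/2})$. Any limit as $\nu\to0$ is a stationary solution of (1), and $H^{5/2}\subset\mathcal C^{3/2}$. ∎
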